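# Smoothing Calabi–Yau varieties with isolated non-canonical singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be a Calabi–Yau variety of dimension at least three with arbitrary isolated Gorenstein singularities. We prove that all obstructions to deforming $Y$ are local. If the singularities are complete intersections and none is terminal, then $Y$ is smoothable. For threefolds with complete intersection singularities we give a necessary and sufficient smoothing criterion. Without the complete intersection hypothesis, we prove that a locally smoothable Kähler $Y$ deforms to a variety with canonical singularities, and we show that "canonical" cannot be replaced by "smooth".

## 1. Introduction

A *Calabi–Yau variety* is a connected compact normal Gorenstein complex space $Y$ of dimension $n\ge 3$ with isolated singularities, such that $\omega_Y\cong\mathcal O_Y$ and a resolution satisfies the $\partial\bar\partial$-lemma. The last condition holds if $Y$ is projective or Kähler. We do not assume that $Y$ is log canonical (lc) or that $H^1(\mathcal O_Y)=0$. We abbreviate "local complete intersection" to lci. For a singular point with log resolution $(\hat X,E)$, put $b^{p,q}=h^q(\hat X,\Omega^p(\log E)(-E))$.

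### Previously known results

* Friedman and Laza [FL] consider $Y$ with one singular point, which is lci and lc but not canonical, under vanishing assumptions on the structure sheaves of $Y$ and its resolution. They find a first-order smoothing if the point is a hypersurface singularity and either it is weighted homogeneous, or $n=3$ and $H^2(\mathcal O_{E_i})=0$ for every component of $E$. They prove unobstructedness if $n=3$ and $\operatorname{Aut}Y$ is discrete.
* Friedman [Fr2], following Namikawa, Gross and Imagi, proves unobstructedness in all dimensions for lc lci singularities when $H^1(\mathcal O_Y)=0$. He also proves a generalized $T^1$-lifting theorem for lc singularities that are not lci.
* Under the same lc, lci and $H^1$ hypotheses, Tenie [Te] deforms $Y$ to a variety with 1-Du Bois singularities. She smooths $Y$ if all singular points are non-1-Du Bois *hypersurface* singularities. For other lci points she assumes an additional local condition, and shows by example that some condition is needed. For threefolds she also gives a sufficient global condition.
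* For Kähler lc $Y$, not necessarily lci, Imagi [Im] shows that general deformations have $b^{1,n-2}=0$. This vanishing does not imply that a singularity is canonical [FL, §2.5]. Extending [Na1], he smooths threefolds that satisfy a global topological condition and whose local Kuranishi spaces have only smoothing components.

All these results assume at least that $Y$ is lc.

### New results

**Theorem 1.** *Let $Y$ be a Calabi–Yau variety and $A'\to A$ a small extension of Artin local $\mathbb C$-algebras. A deformation of $Y$ over $A$ lifts to $A'$ if and only if its germs at the singular points lift. In particular, $\operatorname{Def}(Y)$ is smooth if the germs are unobstructed, for instance lci. All small deformations of $Y$ have trivial dualizing sheaf.*

Write $a(F)$ for the log discrepancy of a divisor $F$.

**Theorem 2.** *Let $Y$ be a Calabi–Yau variety with lci singularities. Suppose that each singular point $x$ satisfies one of the following:*

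(a) *$x$ is not terminal;*

(b) *more generally, $(Y,x)$ is defined by equations of order at least $d\ge2$, and some divisor $F$ over $x$ has $a(F)<d\operatorname{ord}_F(\mathfrak m_x)$;*

(c) *$x$ is a hypersurface singularity with $b^{1,n-2}\neq0$.*

*Then the base and the total space of the Kuranishi family are smooth, and $Y$ is smoothable.*

In particular, **every strict $0$-liminal Calabi–Yau variety in the sense of [FL, Definition 3.1] is smoothable**, in every dimension and embedding codimension. Case (c) incorporates Tenie's hypersurface theorem.

**Theorem 3.** *A Calabi–Yau threefold $Y$ with lci singularities is smoothable if and only if, for every ordinary double point $p$ with link $L_p$, the map $H_3(L_p,\mathbb Q)\to H_3(Y_{\rm reg},\mathbb Q)$ is nonzero.*

This extends the criteria of Friedman [Fr1] and Namikawa [Na2] for nodal and terminal threefolds.

**Theorem 4.** *Let $Y$ be a Kähler Calabi–Yau variety whose singular germs are smoothable. Then $Y$ has arbitrarily small deformations with only canonical singularities.*

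Theorem 4 has no lci, lc or topological hypothesis. The local Kuranishi spaces may be non-reduced and may have non-smoothing components.

**Theorem 5.** *There is a non-smoothable projective Calabi–Yau threefold with exactly one singular point, whose germ is lc, non-canonical, unobstructed and smoothable. It satisfies every condition of [FL, Definition 3.1] except the lci condition.*

Thus Theorem 2 fails if "lci" is replaced by "unobstructed and smoothable", and the conclusion of Theorem 4 cannot be improved to smoothability.

We describe deformations by closed forms, as in the work of Tian, Todorov and Goto. The use of compact supports in this problem is due to Imagi and Friedman (see [Fr2]). Passing to a general point of a stratum is an idea of Namikawa and Steenbrink [NS]. The main new ingredients are Propositions 4.1, 5.1 and 5.3.

## 2. Notation and standard facts

Fix a generator $\omega$ of $\omega_Y$. Put $Z=\operatorname{Sing}Y$ and $V=Y\setminus Z$. Let $X$ be the multigerm $(Y,Z)$, let $U=X\setminus Z$, and let $L$ be the union of the links. Let $\pi:\hat Y\to Y$ be a log resolution, projective over $Y$ and an isomorphism over $V$. Put $E=\pi^{-1}(Z)_{\rm red}$ and $\hat X=\pi^{-1}(X)$. We use small Stein representatives of germs and shrink them without comment.

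**(F1)** Since the depth is at least three, restriction identifies infinitesimal deformations of $Y$ with those of $V$, and those of $X$ with those of $U$ [Sch]. Also $H^1(U,\mathcal O)=0$. The differential of the map $\phi:\operatorname{Def}(Y)\to\operatorname{Def}(X)$ of Kuranishi spaces is the restriction
$$\rho:H^1(V,T_V)\longrightarrow T^1:=H^1(U,T_U)=\bigoplus_{x\in Z}T^1_x .$$

**(F2)** A log resolution $(\hat X,E)$ of an isolated Cohen–Macaulay singularity of dimension $m\ge3$ satisfies $H^1(K_{\hat X})=H^1(\mathcal O_{\hat X})=0$, and $b^{p,q}=0$ for $p+q>m$. See [FL, §1.1].

**(F3)** The Hodge spectral sequence of $\Omega^\bullet_{\hat Y}(\log E)$ degenerates at $E_1$. This is Deligne's theorem; see [Fr2, §2.1] for the dual statement under the $\partial\bar\partial$ hypothesis, which is independent of the resolution.

Let $A^\bullet(\hat Y,\log E)$ be the total Dolbeault complex of $\Omega^\bullet_{\hat Y}(\log E)$. It computes $H^*(V,\mathbb C)$. Let $F^p$ denote forms of holomorphic degree at least $p$.

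**Lemma 2.1.** *If $\gamma\in F^pA^{n+1}(V)$ has compact support and is exact on $V$, then $\gamma=d\beta$ for some $\beta\in F^pA^n(\hat Y,\log E)$.*

*Proof.* Extend $\gamma$ by zero. By (F3), the map $H^{n+1}(F^pA^\bullet(\hat Y,\log E))\to H^{n+1}(V,\mathbb C)$ is injective. ∎

For a closed form $\alpha\in F^{n-1}A^n(U)$, write $\alpha^{n-1,1}=\varphi\lrcorner\,\omega$ and put $\theta(\alpha)=[\varphi]\in T^1$. Every element of $T^1$ arises in this way, because $H^1(U,\Omega^n)=0$. Define the $\mathcal O_X$-submodule
$$T_{\log}=\operatorname{im}\big(H^1(\hat X,\Omega^{n-1}(\log E))\to H^1(U,\Omega^{n-1})\cong T^1\big).$$

**Lemma 2.2.** *Every closed $\alpha\in F^{n-1}A^n(U)$ can be written near $Z$ as $\gamma+\beta$, where $\gamma\in F^{n-1}A^n(V)$ and $\beta\in F^{n-1}A^n(\hat X,\log E)$ are closed. Hence $T^1=\operatorname{im}\rho+T_{\log}$.*

*Proof.* Let $\chi$ be a cut-off function equal to $1$ near $Z$. Lemma 2.1 gives $d(\chi\alpha)=d\beta$ with $\beta\in F^{n-1}A^n(\hat Y,\log E)$. Then $\beta$ is closed near $E$. Take $\gamma=\chi\alpha-\beta$. ∎

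For lc singularities, first-order statements of this kind underlie [NS] and [Te].

## 3. Proof of Theorem 1

A *volume form* on a deformation is a relative holomorphic $n$-form on its smooth locus that reduces to $\omega$. On $V$ or $U$, consider pairs
$$\varphi\in A^{0,1}(T)\otimes\mathfrak m_A,\qquad u\in 1+C^\infty\otimes\mathfrak m_A,$$
and put $\Omega=e^{\varphi\lrcorner}(u\omega)$. The Tian–Todorov identity, in the form given in [LRY], reads
$$d\Omega=e^{\varphi\lrcorner}\Big(\bar\partial(u\omega)+\partial(\varphi\lrcorner\, u\omega)+\big(\bar\partial\varphi-\tfrac12[\varphi,\varphi]\big)\lrcorner\, u\omega\Big).\tag{3.1}$$
Inside the parentheses, the first two terms have type $(n,1)$ and the last has type $(n-1,2)$. Thus $d\Omega=0$ exactly when $\varphi$ defines a deformation on which $\Omega$ is a volume form. Every deformation with a volume form is represented in this way after choosing a $C^\infty$ trivialization. Such trivializations lift along small extensions.

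Let $J=\ker(A'\to A)$. Suppose $d\Omega=0$, and let $(\varphi',u')$ be any lift to $A'$, with associated form $\Omega'$. Since $\mathfrak m_{A'}J=0$, we have:

1. $d\Omega'\in F^{n-1}A^{n+1}\otimes J$. If $\varphi'$ is integrable, then $d\Omega'\in F^nA^{n+1}\otimes J$.
2. Changing the lift adds an arbitrary element of $F^{n-1}A^n\otimes J$ to $\Omega'$. Changing only $u'$ adds an arbitrary element of $F^nA^n\otimes J$.

Volume forms always lift locally. Indeed, a volume form on $U_A$ extends to a section of $\omega_{X_A/A}$ by depth. The relative dualizing sheaf is invertible and commutes with base change, so this section lifts to any lifting $X_{A'}$.

*Volume forms lift globally.* Suppose $Y_{A'}$ lifts $Y_A$, and $\Omega$ is a volume form on $Y_A$. Represent $V_{A'}$ by an integrable $\varphi'$. Using a cut-off function, choose $u'$ so that $\Omega'$ is a volume form near $Z$. Then $d\Omega'\in F^nA^{n+1}(V)\otimes J$ is exact and compactly supported. By Lemma 2.1 it equals $d\beta$ with $\beta\in F^nA^n(V)\otimes J$. So $\Omega'-\beta$ is a volume form on $Y_{A'}$.

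By induction, $\omega$ extends compatibly to all orders. By Grauert's comparison theorem, it extends to a generator of the relative dualizing sheaf of the Kuranishi family.

*Deformations lift.* Suppose the germ of $Y_A$ has a lifting $X_{A'}$. Choose a volume form on $Y_A$, represented by $(\varphi,u)$, and lift it to $X_{A'}$. This gives a lift of $(\varphi,u)|_U$ whose associated form is closed. Using a cut-off function, choose a lift $(\varphi',u')$ on $V$ that agrees with it near $Z$.

Then $d\Omega'\in F^{n-1}A^{n+1}(V)\otimes J$ is exact and compactly supported. Lemma 2.1 gives $\beta\in F^{n-1}A^n(V)\otimes J$ with $d(\Omega'-\beta)=0$. By (2), this defines a lifting of $V_A$, and hence of $Y_A$ by (F1). The converse is immediate. ∎

## 4. Complete intersections

**Proposition 4.1.** *Let $(X,x)$ be an isolated lci singularity of dimension $n\geq 3$ satisfying (a), (b) or (c). For a suitable log resolution, $T_{\log}\subset\mathfrak m_xT^1_x$.*

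*Proof.* Condition (a) gives a divisor over $x$ with $a(F)\le1$. It therefore implies (b), with $d=2$, in a minimal embedding.

Assume (b). Write $X=\{f_1=\dots=f_r=0\}\subset\mathbb C^{n+r}$, with coordinates $z_j$ and all $f_i$ of order at least $d$. Choose a resolution on which $F$ appears and $\mathfrak m_x\mathcal O_{\hat X}=\mathcal O(-R)$ is invertible. Put
$$G=K_{\hat X/X}+E=\sum a(E_i)E_i .$$
Contraction with $\omega$ identifies $T_{\hat X}(-\log E)(G)$ with $\Omega^{n-1}_{\hat X}(\log E)$.

The divisor $-R$ is relatively nef and has support $E$. For small rational $\varepsilon>0$ we have $G-R=K_{\hat X/X}+\lceil-(1-\varepsilon)R\rceil$. Relative Kawamata–Viehweg vanishing gives
$$H^1(\hat X,\mathcal O(G-R))=0.\tag{4.1}$$

Represent an element of $T_{\log}$ by a $\bar\partial$-closed $(0,1)$-form $\varphi$ with values in $T_{\hat X}(-\log E)(G)$. Logarithmic vector fields preserve $\mathcal O(-R)$, so $\varphi(z_j)$ has values in $\mathcal O(G-R)$. By (4.1), $\varphi(z_j)=\bar\partial w_j$ for smooth sections $w_j$ of $\mathcal O(G-R)$. Set
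$$g_i=\sum_j w_j\,\frac{\partial f_i}{\partial z_j}.$$
Then $\bar\partial g_i=\varphi(f_i)=0$, so $g_i\in H^0(\hat X,\mathcal O(G-dR))$. By normality $g_i$ is a holomorphic function on $X$. By (b) it vanishes along $F$, so $g_i\in\mathfrak m_x$.

By construction, $[\varphi]$ is the image of $(g_1,\dots,g_r)$ under the $\mathcal O_X$-linear connecting map of
$$0\to T_U\to\mathcal O_U^{\,n+r}\to\mathcal O_U^{\,r}\to0 .$$
Hence $[\varphi]\in\mathfrak m_xT^1_x$.

Assume (c). We argue as in [FL, proof of Theorem 2.1(i)]. By (F2) and the connectivity of the link,
$$H^2(\hat X,\Omega^{n-1}(\log E))=\operatorname{Gr}_F^{n-1}H^{n+1}(L)=0.$$
Thus $T^1_x/T_{\log}\cong H^2_E(\Omega^{n-1}(\log E))$, which has dimension $b^{1,n-2}\ne0$ by duality. A proper submodule of the cyclic module $T^1_x$ lies in $\mathfrak m_xT^1_x$. ∎

**Proof of Theorem 2.** By Theorem 1, $\operatorname{Def}(Y)$ is smooth. By Lemma 2.2 and Proposition 4.1,
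$$H^1(V,T_V)\longrightarrow T^1_x/\mathfrak m_xT^1_x\cong\mathbb C^r\quad\text{is surjective}\tag{4.2}$$
at every singular point, where $r$ is the embedding codimension.

Near $x$, the Kuranishi family is given by $r$ equations $f_i(z,s)=0$. Statement (4.2) says that $(\partial f_i/\partial s_k)$ has rank $r$ at the origin. So the total space is smooth along $Y$, and hence everywhere after shrinking the base. By properness and Sard's theorem, the singular fibres lie over a proper analytic subset. A general disc through the origin gives a smoothing. ∎

The next lemma is a known period argument; compare [Wu]. Put $q=x_1^2+\dots+x_4^2$.

**Lemma 4.2.** *Let $Y$ be a smoothable Calabi–Yau threefold. Suppose $(Y,p)\cong\{q=0\}/\Gamma$, where $\Gamma$ is trivial or $\{\pm1\}$. Then $H_3(L_p,\mathbb Q)\to H_3(V,\mathbb Q)$ is nonzero.*

*Proof.* The family $\{q=\epsilon\}/\Gamma$ is semiuniversal, since by (F1) its Kodaira–Spencer map is an isomorphism. So a smoothing has the form $\{q=\epsilon(t)\}/\Gamma$ near $p$, with $\epsilon\not\equiv0$.

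By Theorem 1, $\omega$ extends to forms $\omega_t$. On $\{q=\epsilon\}$, the form $\omega_t$ is a unit $u$ times the residue of $dx/(q-\epsilon)$. Its integral over the sphere $\sqrt\epsilon\,S^3$ is $c\,\epsilon\,(u(p)+o(1))$ with $c\ne0$. The image of this sphere is therefore nonzero in $H_3(Y_t,\mathbb Q)$.

This class comes from $L_p\cong(S^3/\Gamma)\times S^2$, the boundary of the Milnor fibre. Finally, $H_3(L_p)\to H_3(Y_t)$ factors through the homology of the complement of the Milnor fibres, which is $H_3(V)$. ∎

**Proof of Theorem 3.** Necessity follows from Lemma 4.2. For sufficiency it is enough to prove (4.2) at every singular point.

A terminal Gorenstein threefold singularity is a hypersurface singularity, by Reid's theorem. Unless it is an ordinary double point, it has $b^{1,1}\ne0$ [NS, Theorem 2.2]. So (a) or (c), and hence (4.2), holds at every singular point other than the ordinary double points.

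Let $p$ be an ordinary double point, so $T^1_p=\mathbb C$. By hypothesis, $H^3(V)\to H^3(L_p)$ is nonzero. Its target has Hodge type $(2,2)$. By strictness, some closed $\gamma\in F^2A^3(V)$ is not exact near $p$.

If $\theta(\gamma)$ vanished in $T^1_p$, then $\gamma$ would be cohomologous near $p$ to a holomorphic $3$-form. Such a form extends to a small resolution of the germ. This resolution retracts onto $\mathbb P^1$, so the form is exact, a contradiction. Hence (4.2) holds at $p$. ∎

## 5. Arbitrary smoothable singularities

We prove Theorem 4 by comparing two bounds for the dimension of the preimage in $\operatorname{Def}(Y)$ of a local smoothing component.

### 5.1. Local results

Let $(X,x)$ be an isolated Gorenstein singularity of dimension $n\ge3$. A *semistable smoothing* consists of a smoothing $t:(\mathcal X,x)\to\Delta$ and a projective resolution $\tilde{\mathcal X}\to\mathcal X$ such that:

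* the resolution is an isomorphism over $\mathcal U=\mathcal X\setminus\{x\}$;
* the preimage $W$ of $x$ is a divisor;
* $D=\operatorname{div}(t)=\hat X+W$ is reduced with simple normal crossings.

Then $\hat X$ is a log resolution of $X$, with $E=\hat X\cap W$. Put
$$\Lambda^\bullet=\Omega^\bullet_{\tilde{\mathcal X}/\Delta}(\log D),\qquad\Theta=(\Lambda^1)^\vee .$$
Note that $\Lambda^\bullet|_{\hat X}=\Omega^\bullet_{\hat X}(\log E)$. Let $M$ be the Milnor fibre, and let $P_M\subset H^n(L,\mathbb C)$ be the image of $H^n(M,\mathbb C)$. Let $S$ be the irreducible component of $\operatorname{Def}(X)_{\rm red}$ containing the smoothing. We use two known theorems.

**(F4)** (Steenbrink [St].) The complexes $\Lambda^\bullet\otimes\mathcal O_W$ and $\Lambda^\bullet\otimes\mathcal O_E$ compute $H^*(M)$ and $H^*(L)$. Their Hodge spectral sequences degenerate at $E_1$ and give the Hodge filtrations of mixed Hodge structures. Restriction $H^*(M)\to H^*(L)$ is a morphism of mixed Hodge structures.

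**(F5)** (Greuel–Looijenga [GL].) $\dim S=\dim\operatorname{coker}\big(\operatorname{Der}(\mathcal X/\Delta)\to\operatorname{Der}(X)\big)$.

Extend $\omega$ to a generator $\omega_t$ of $\omega_{\mathcal X/\Delta}$. It identifies $\Lambda^{n-1}|_{\mathcal U}$ with $T_{\mathcal U/\Delta}$. By depth,
$$N:=H^1(\mathcal U,T_{\mathcal U/\Delta})=\operatorname{Ext}^1(\Omega^1_{\mathcal X/\Delta},\mathcal O_{\mathcal X}),$$
which is a module of finite length. Let $N'\subset N$ be the sum of the images of $H^1(\tilde{\mathcal X},\Lambda^{n-1})$ and $H^1(\tilde{\mathcal X},\Theta)$. Let $T'\subset T^1$ be the image of $N'$ under restriction to $U$.

**Proposition 5.1.** *We have $\dim S\ge\dim T'$. If equality holds, then $(X,x)$ is canonical.*

*Proof.* Consider the exact sequence $0\to T_{\mathcal U/\Delta}\xrightarrow{t}T_{\mathcal U/\Delta}\to T_U\to0$. It shows that $N/tN$ embeds in $T^1$. Together with (F5), it gives
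$$\dim S=\dim\ker(t|_N)=\dim N/tN\ge\dim T' .$$
Suppose equality holds. Then $N=N'$ by Nakayama's lemma. We show that the volumes of the nearby fibres stay bounded.

Choose a smooth $(1,0)$ vector field $v$ on $\mathcal U$ with $v(t)=1$. Then $[\bar\partial v]\in N=N'$. After changing $v$ by a vertical field, we have
$$\bar\partial v=\psi_1+\psi_2,$$
where $\psi_1\lrcorner\,\omega_t$ and $\psi_2$ extend to smooth $\bar\partial$-closed $(0,1)$-forms on $\tilde{\mathcal X}$, with values in $\Lambda^{n-1}$ and $\Theta$ respectively.

Put $\eta=dt\wedge\omega_t$, and define divergence by $(\operatorname{div}w)\eta=\partial(w\lrcorner\,\eta)$. This is a holomorphic differential operator, so it extends to Dolbeault complexes and commutes with $\bar\partial$. We observe:

* $(\operatorname{div}\psi_1)\eta$ is smooth on $\tilde{\mathcal X}$, because $dt\wedge\Lambda^{n-1}\subset t\,\Omega^n_{\tilde{\mathcal X}}(\log D)\subset\Omega^n_{\tilde{\mathcal X}}$.
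* $\operatorname{div}\psi_2$ is smooth on $\tilde{\mathcal X}$, because $\psi_2$ has logarithmic coefficients and the divisor of $\eta$ is supported on $D$.

Both forms are $\bar\partial$-closed. By (F2) for $\mathcal X$, both are $\bar\partial$-exact on $\tilde{\mathcal X}$. Since holomorphic functions on $\mathcal U$ extend to $\mathcal X$, we obtain
$$(\operatorname{div}v)\,\eta=\sigma+g\,\eta,\tag{5.1}$$
where $\sigma$ is a smooth $(n+1,0)$-form and $g$ is a smooth function on $\tilde{\mathcal X}$.

Let $\chi\ge0$ be a compactly supported cut-off function on $\mathcal X$, equal to $1$ near $x$. For small $t\ne0$ put $I(t)=\int_{X_t}\chi|\omega_t|^2$. The divergence theorem, applied against test functions of $t$, gives
$$\frac{\partial I}{\partial t}=\int_{X_t}\big(v(\chi)+\chi\operatorname{div}v\big)|\omega_t|^2 .$$
The contribution of $v(\chi)$ is bounded, since $d\chi$ has compact support in $\mathcal U$.

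In local coordinates with $t=z_0\cdots z_k$, the form $\sigma/dt$ is a bounded multiple of
$$\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_k}{z_k}\wedge dz_{k+1}\wedge\dots\wedge dz_n .$$
Hence $\int_{X_t}\chi|\sigma/dt|^2=O(|\log|t||^n)$. As $I$ is real, (5.1) and the Cauchy–Schwarz inequality give
$$|d\log(1+I)|\le C\,\big|\log|t|\big|^n .$$
The right side is integrable along a radius, so $I$ is bounded. By Fatou's lemma, $\omega$ is square integrable near $x$. It therefore extends holomorphically to $\hat X$, which means that $x$ is canonical. ∎

**Lemma 5.2.** *If $\beta\in F^{n-1}A^n(\hat X,\log E)$ is closed and $[\beta]\in P_M$, then $\theta(\beta)\in T'$.*

*Proof.* We first show that $H^2(\tilde{\mathcal X},\Lambda^{n-1})=0$. Use the exact sequences
$$0\to\Omega^n_{\tilde{\mathcal X}}(\log D)(-D)\to\Omega^n_{\tilde{\mathcal X}}(\log W)(-W)\to K_{\hat X}\to0,$$
$$0\to\Lambda^{n-1}\to\Omega^n_{\tilde{\mathcal X}}(\log D)\to\Lambda^n\cong K_{\tilde{\mathcal X}}\to0 .$$
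Since $D$ is principal, the first sequence and (F2) give $H^2(\Omega^n_{\tilde{\mathcal X}}(\log D))=0$. The second sequence and (F2) then give the claim. Consequently
$$H^1(\tilde{\mathcal X},\Lambda^{n-1})\to H^1(D,\Lambda^{n-1}|_D)\quad\text{is surjective.}\tag{5.2}$$

Now tensor $0\to\mathcal O_D\to\mathcal O_{\hat X}\oplus\mathcal O_W\to\mathcal O_E\to0$ with $F^{n-1}\Lambda^\bullet$. By (F4), we get an exact sequence
$$\mathbb H^n(F^{n-1}\Lambda^\bullet|_D)\to\mathbb H^n(F^{n-1}\Omega_{\hat X}^\bullet(\log E))\oplus F^{n-1}H^n(M)\to F^{n-1}H^n(L).$$
By strictness, $[\beta]\in P_M\cap F^{n-1}H^n(L)$ comes from $F^{n-1}H^n(M)$. So the class of $\beta$ lifts to the first group. Project this lift to $H^1(D,\Lambda^{n-1}|_D)$ and apply (5.2). ∎

### 5.2. The lower bound

Let $Y$ be a Kähler Calabi–Yau variety, with a semistable smoothing chosen at each singular point. Use these smoothings to define $\hat Y$. Let $S$ now denote the product of the local components, and let $T'$ and $P_M$ denote the corresponding direct sums. Let $P_V\subset H^n(L)$ be the image of $H^n(V)$.

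**Proposition 5.3.** *The analytic subspace $Q=\phi^{-1}(S)\subset\operatorname{Def}(Y)$ satisfies*
$$\dim Q\ \ge\ \dim\rho^{-1}(T')+\dim S-\dim T' .$$

*Proof.* **Step 1.** *If $\alpha\in F^{n-1}A^n(U)$ is closed and $[\alpha]\in P_V+P_M$, then $\theta(\alpha)\in\operatorname{im}\rho+T'$.*

Write $\alpha=\gamma+\beta$ as in Lemma 2.2. Then $[\beta]\in(P_V+P_M)\cap F^{n-1}H^n(L)$. Apply strictness to $H^n(V)\oplus H^n(M)\to H^n(L)$. It gives a closed form $\beta'\in F^{n-1}A^n(\hat Y,\log E)$ with $[\beta-\beta']\in P_M$. Now $\theta(\gamma+\beta')\in\operatorname{im}\rho$, and $\theta(\beta-\beta')\in T'$ by Lemma 5.2.

**Step 2.** *If $X_A$ is induced by a map $\operatorname{Spec}A\to S$, then every volume form on $X_A$ has class in $P_M\otimes A$.*

We may treat one singular point at a time. The family over $S$ is smooth and differentiably trivial near $L$. For $c\in H_n(L)$, the integral over $c$ of a section of the relative dualizing sheaf is a holomorphic function on $S$, and its formation commutes with base change.

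The locus of smooth fibres in $S$ is connected and dense. If $c$ bounds in $M$, then it bounds in every smooth fibre. The integral then vanishes identically, since $S$ is reduced. Every section of $\omega_{X_A/A}$ is an $A$-linear combination of pullbacks of such sections, so Step 2 follows.

**Step 3.** Put
$$k=\dim\ker\rho,\qquad c=\dim\big((\operatorname{im}\rho+T')/\operatorname{im}\rho\big).$$
The fibre of $Q\to S$ has tangent space $\ker\rho$. Hence $\widehat{\mathcal O}_Q=P/\mathfrak a$, where $P=\widehat{\mathcal O}_S[[u_1,\dots,u_k]]$ has maximal ideal $\mathfrak n$, and $\mathfrak a\subset\mathfrak n^2+\mathfrak m_SP$. It suffices to show that $\mathfrak a$ is generated by $c$ elements, since then
$$\dim Q\ge\dim S+k-c=\dim S+\dim\rho^{-1}(T')-\dim T'.$$

For $e\gg0$, put $A'=P/(\mathfrak{na}+\mathfrak n^e)$ and $A=P/(\mathfrak a+\mathfrak n^e)$. By Artin–Rees, $A'\to A$ is a small extension with kernel $J=\mathfrak a/\mathfrak{na}$. Let $Y_A$ be the tautological deformation. Its germ has the lifting $X_{A'}$ induced by the structure map $s':\operatorname{Spec}A'\to S$.

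By Theorem 1 and versality, $\operatorname{Spec}A\to\operatorname{Def}(Y)$ extends to a map $b':\operatorname{Spec}A'\to\operatorname{Def}(Y)$. Let $Y_{A'}$ be the induced deformation, and put
$$\delta=\phi b'-s'\in T^1\otimes J .$$
This is the difference class of two liftings of $X_A$: the germ of $Y_{A'}$, and $X_{A'}$.

Choose a volume form $\Omega_1$ on $Y_{A'}$ and a volume form $\Omega_2$ on $X_{A'}$ with the same reduction to $A$. Represent them as in §3, using trivializations that agree over $A$. Then $\alpha=\Omega_1-\Omega_2\in F^{n-1}A^n(U)\otimes J$ is closed, and $\theta(\alpha)=\pm\delta$. We have $[\Omega_1]\in P_V\otimes A'$, and $[\Omega_2]\in P_M\otimes A'$ by Step 2. Hence $[\alpha]\in(P_V+P_M)\otimes J$, and Step 1 gives
$$\delta\in(\operatorname{im}\rho+T')\otimes J .$$

Suppose $\dim J>c$. Then there is a hyperplane $J_1\subset J$ such that the image of $\delta$ modulo $J_1$ lies in $\operatorname{im}\rho\otimes J/J_1$. Over $A''=A'/J_1$ we can therefore modify $b'$ so that $\phi b'=s'$. This gives an $\widehat{\mathcal O}_S$-algebra map $P/\mathfrak a\to A''$ lifting $P/\mathfrak a\to A$.

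The resulting map $P\to A''$ differs from the quotient map by an $\widehat{\mathcal O}_S$-derivation into $J/J_1$. Such a derivation kills $\mathfrak n^2+\mathfrak m_SP$, which contains $\mathfrak a$. So the quotient map kills $\mathfrak a$. This is a contradiction, because it maps $\mathfrak a$ onto $J/J_1\ne0$. Thus $\dim J\le c$. ∎

### 5.3. General points

We use openness of versality, both for compact spaces and for the multigerm of singular points in a family of isolated singularities [Bi].

**Lemma 5.4.** *Let $\mathcal Y\to B$ be a proper flat family of locally smoothable Calabi–Yau varieties over a reduced base. For a dense set of points $b\in B$, every singular point $x\in Y_b$ has a semistable smoothing such that the Kodaira–Spencer map $T_bB\to T^1_x$ has image in $T'$.*

*Proof.* We start with any nonempty open subset of $B$ and repeatedly replace it by smaller nonempty open subsets. We may thus assume that $B$ is smooth and connected, and that the singular points of the fibres form disjoint sections. It suffices to treat one section.

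Near a point of this section, the family is induced by a map $h$ from $B$ to a local Kuranishi space. By openness of versality, each $h(b)$ is a limit of points with smooth fibre. So $h$ maps into a single smoothing component $S$. Let $\Sigma\subsetneq S$ be its discriminant.

Resolve $B\times S$ so that the preimages of $B\times\Sigma$ and of the graph of $h$ are simple normal crossing divisors. Some component over the graph dominates $B$. At a general point of this component there are coordinates $(b,t,w)$ in which both preimages are $\{t=0\}$. Setting $w=0$ and shrinking, we obtain
$$\Psi:B\times\Delta\to S,\qquad\Psi(b,0)=h(b),\qquad\Psi(b,t)\notin\Sigma\ \text{ for }t\ne0 .$$

The induced family $\mathcal X'\to B\times\Delta$ is smooth outside the given section over $t=0$. Apply semistable reduction [KKMS] to $t:\mathcal X'\to\Delta$. After a base change in $t$, we obtain a projective resolution that is an isomorphism outside the section. The preimage of the section is a divisor, and the zero fibre is reduced with simple normal crossings. By Sard's theorem we may assume that all strata of the zero fibre are smooth over $B$.

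The resolution now has local coordinates $(b,z)$ with $t=z_0\cdots z_k$. Its fibre over each $b$ is therefore a semistable smoothing $\tilde{\mathcal X}$. Lift a vector in $T_bB$ in each such chart by keeping $z$ constant. The differences of these lifts define a class in $H^1(\tilde{\mathcal X},\Theta)$, and its restriction to $U$ is the Kodaira–Spencer class. ∎

**Proof of Theorem 4.** Small deformations of $Y$ are Kähler [Im, §4], and they have trivial dualizing sheaf by Theorem 1. So we may choose a representative $K$ of $\operatorname{Def}(Y)$ over which the family is everywhere versal and all fibres are Kähler Calabi–Yau varieties.

Let $B\subset K$ be the set of points with locally smoothable fibre. By openness of versality, $B$ is the preimage of the union of the smoothing components of $\operatorname{Def}(X)$. Thus $B$ is a closed analytic subset, and it contains $0$.

Choose $b\in B$ arbitrarily close to $0$, together with semistable smoothings, as in Lemma 5.4. Form $S$, $T'$, $\rho$ and $Q$ for the variety $Y_b$.

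By versality, the Kuranishi family of $Y_b$ is induced by a map $\operatorname{Def}(Y_b)\to(K,b)$. The fibres over $Q$ are locally smoothable, so this map sends $Q_{\rm red}$ into $B$. By the choice of $b$, the Zariski tangent space of $Q_{\rm red}$ lies in $\rho^{-1}(T')$. Hence
$$\dim Q\le\dim\rho^{-1}(T').$$
Proposition 5.3 now gives $\dim S\le\dim T'$. By Proposition 5.1, equality holds at each singular point of $Y_b$, and each such point is canonical. ∎

## 6. Proof of Theorem 5

Let $x_1,\dots,x_4,y,z$ be coordinates on $\mathbb P(1,1,1,1,2,4)$, and let $q=\sum x_i^2$. Choose general forms $f(x)$ and $g(x)$ of degrees $4$ and $8$. For small $s$ put
$$\bar Y_s=\{\,q=0,\quad sz^2+z(y^2+f)+y^4+g=0\,\}.$$
The degrees and the weights both sum to $10$. So $\bar Y_s$ is Cohen–Macaulay with trivial dualizing sheaf, and $H^1(\mathcal O)=H^2(\mathcal O)=0$. By Bertini's theorem it is smooth where $x\ne0$, for $s=0$ and for all small $s\neq0$.

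There are two points with $x=0$, given by $s+w+w^2=0$ with $w=y^2/z$. At such a point with $y\ne0$, we can eliminate $z$ in the chart $y=1$, uniformly in $s$. The germ there is $\{q=0\}/\pm1$, the anticanonical cone over the quadric surface $C=\{q=0\}\subset\mathbb P^3$.

Blow up the point with $w$ near $-1$ in each fibre. This is a simultaneous crepant resolution of that rational singularity. We obtain a family of projective Calabi–Yau threefolds $Y_s$ with $H^1(\mathcal O)=H^2(\mathcal O)=0$, each having one singular point $p_s$. We claim that $Y_0$ is the required example. Solving for $z$ shows that $Y_0$ is a rational variety, so $H^i(\mathcal O_{\hat Y_0})=0$ for $i>0$.

*The germ at $p_0$.* It is $\tilde X/\mu_4$, where
$$\tilde X=\{q=0,\ y^2+f+y^4+g=0\}\subset(\mathbb C^5,0)$$
and $\mu_4$ acts with weights $(1,1,1,1,2)$. The action on $\mathbb C^5$ is free off the $y$-axis, so it is free on $\tilde X\setminus\{0\}$. The weighted blow-up resolves $\tilde X$. Its exceptional divisor is the smooth K3 surface $\{q=y^2+f=0\}$, with log discrepancy $6-2-4=0$. Thus $\tilde X$ and its quotient are lc but not canonical.

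For $0<|\epsilon'|\ll|\epsilon|\ll1$, the equations
$$q+\epsilon y=0,\qquad y^2+f+y^4+g=\epsilon'$$
define a smooth $\mu_4$-invariant fibre that misses the $y$-axis. So the quotient germ is smoothable.

The germ is also unobstructed. An obstruction class in $H^2(U,T_U)$ pulls back to zero on $\tilde X\setminus\{0\}$, by (F1) and because $\tilde X$ is lci. Pullback along this finite étale cover is injective, so the class vanishes. By Theorem 1, $\operatorname{Def}(Y_0)$ is smooth.

*Non-smoothability.* Suppose $Y_0$ were smoothable. Since $\operatorname{Def}(Y_0)$ is irreducible, smooth fibres would be dense in it. Then $Y_s$ would be smoothable for small $s\ne0$.

For such $s$, the germ at $p_s$ is $\{q=0\}/\pm1$. The coordinates $x$ define a morphism $V_s=Y_s\setminus\{p_s\}\to C$. It restricts to a circle bundle $L\to C$ on the link of $p_s$. By the Gysin sequence, $H^2(C)\to H^2(L)$ is surjective. Hence $H^2(V_s)\to H^2(L)$ is surjective.

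By Stokes' theorem, $\int_L\alpha\cup\beta=0$ for all $\alpha\in H^2(V_s)$ and $\beta\in H^3(V_s)$. Poincaré duality on $L$ then shows that $H^3(V_s)\to H^3(L)$ is zero. This contradicts Lemma 4.2. ∎
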